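\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\aut#1{\mathrm{Aut}(#1)}
\def\mlt#1{\mathrm{Mlt}(#1)}
\def\inn#1{\mathrm{Inn}(#1)}
\def\nuc#1{\mathrm{Nuc}(#1)}
\def\mnuc#1{\mathrm{Nuc}_\mu(#1)}
\def\A{\mathsf A}
\def\Ab{\overline{\mathsf A}}

\begin{document}

\title{Automorphic loops are abelian-by-Moufang}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Automorphic loops are the loops whose inner mapping groups consist of automorphisms. We prove that every automorphic loop, finite or infinite, has a normal subloop that is an abelian group and whose factor loop is Moufang. It follows that every simple automorphic loop, of any cardinality, is a group.

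We also show that finite automorphic loops have Sylow subloops, and that finite solvable automorphic loops have Hall subloops.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{loop} is a set $Q$ with a multiplication and a neutral element $1$ such that the \emph{translations} $R_x:y\mapsto yx$ and $L_x:y\mapsto xy$ are permutations of $Q$. Permutations act on the right, and we write $y/x=yR_x^{-1}$, $x\backslash y=yL_x^{-1}$ and $g^h=h^{-1}gh$. The translations generate the \emph{multiplication group} $\mlt{Q}$. Its elements fixing $1$ are the \emph{inner mappings}, and they form the group $\inn{Q}$. Examples are
\begin{align*}
 R_{x,y}&=R_xR_yR_{xy}^{-1},& L_{x,y}&=L_xL_yL_{yx}^{-1},\\
 M_{x,y}&=L_xR_yL_x^{-1}R_y^{-1},& T_x&=R_xL_x^{-1}.
\end{align*}
The loop $Q$ is \emph{automorphic} if $\inn{Q}\le\aut{Q}$, and \emph{Moufang} if it satisfies $(xy)(zx)=(x\cdot yz)x$. Groups and commutative Moufang loops are automorphic.

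A subloop is \emph{normal} if $\inn{Q}$ preserves it, and $Q\ne1$ is \emph{simple} if $1$ and $Q$ are its only normal subloops. A \emph{subgroup} of $Q$ is an associative subloop. A loop is \emph{solvable} if it has a finite subnormal series whose factors are abelian groups. The \emph{middle nucleus} $\mnuc{Q}$ consists of all $b$ with $xb\cdot y=x\cdot by$ for every $x$, $y\in Q$, and the \emph{nucleus} $\nuc{Q}$ consists of the elements that associate in this way in all three positions. Our general reference is \cite{Br}.

\subsection{Simple automorphic loops}

The theory of automorphic loops goes back to Bruck and Paige \cite{BP}. Johnson, Kinyon, Nagy and Vojt\v{e}chovsk\'y \cite{JKNV} showed by a computer search that a simple automorphic loop is a group if its order is less than $2500$, or if it is commutative of order less than $2^{12}$. Cameron and Leemans raised the first bound to $4096$, see \cite[Proposition 3.9]{Vo}. Grishkov, Kinyon and Nagy \cite{GKN} proved that finite commutative automorphic loops are solvable, and Kinyon, Kunen, Phillips and Vojt\v{e}chovsk\'y \cite{KKPV} proved the same for automorphic loops of odd order.

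Recently Yi \cite{Yi} proved that every \emph{finite} simple automorphic loop is a group. That proof separates odd from even order and uses the Baer--Suzuki, Glauberman $Z^*$ and Feit--Thompson theorems, so finiteness is essential to it.

Our main result assumes neither finiteness nor simplicity. For an automorphic loop $Q$, let $W(Q)$ be the subloop generated by all elements $(yx\cdot x^{-1})/y$ with $x$, $y\in Q$.

\begin{theorem}\label{Th:Main}
Let $Q$ be an automorphic loop. Then $W(Q)$ is an abelian normal subgroup of $Q$, and $Q/W(Q)$ is a Moufang loop.
\end{theorem}

An automorphic Moufang loop is commutative of exponent dividing $3$ modulo its nucleus \cite{KKP}. Thus every automorphic loop has a normal series with three factors: an abelian group, a group, and a commutative Moufang loop of exponent dividing $3$. This removes every restriction on the order from the results of \cite{JKNV} and \cite{Yi} on simple loops:

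\begin{theorem}\label{Th:Simple}
Every simple automorphic loop, finite or infinite, is a group.
\end{theorem}

No finite group theory enters the proofs of Theorems \ref{Th:Main} and \ref{Th:Simple}. The solvability theorem of \cite{GKN} is strengthened as follows.

\begin{corollary}\label{Cr:Commutative}
Let $Q$ be a commutative automorphic loop. If $Q$ is finitely generated, then $Q$ is solvable. If every element of $Q$ is a cube, for instance if $Q$ has exponent two, then both $W(Q)$ and $Q/W(Q)$ are abelian groups.
\end{corollary}

\subsection{Sylow and Hall subloops}

For a set of primes $\pi$, a \emph{Hall $\pi$-subloop} of a finite loop $Q$ is a subloop whose order is the $\pi$-part of $|Q|$. When $\pi=\{p\}$ it is a \emph{Sylow $p$-subloop}. Greer \cite{Gr} obtained such subloops in commutative automorphic loops of odd order. Yi \cite{Yi} deduces the Lagrange and Cauchy Theorems for all finite automorphic loops, and discusses the Sylow existence problem. We solve it:

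\begin{theorem}\label{Th:Sylow}
A finite automorphic loop has a Sylow $p$-subloop for every prime $p$. If it is solvable, it has a Hall $\pi$-subloop for every set of primes $\pi$.
\end{theorem}

\subsection{Open problems}

Our arguments do not decide the following two questions.

\begin{problem}
In an automorphic loop $Q$, is $st\cdot x=s\cdot tx$ for all $s$, $t\in W(Q)$ and $x\in Q$?
\end{problem}

\begin{problem}
In a finite automorphic loop, is every subloop of $p$-power order contained in a Sylow $p$-subloop?
\end{problem}

\subsection{Summary of content}

The known facts that we need are collected in \S\ref{Sc:Triples}. In \S\ref{Sc:TwoGenerators} we use a ternary operation invariant under $\mlt{Q}$ to find many associating triples that involve the generators of $W(Q)$. An exchange principle, which plays the role of linearization in algebras, is established in \S\ref{Sc:Exchange}. Theorem \ref{Th:Main} is proved in \S\ref{Sc:Abelian}, Theorem \ref{Th:Simple} and Corollary \ref{Cr:Commutative} in \S\ref{Sc:Simple}, and Theorem \ref{Th:Sylow} in \S\ref{Sc:Sylow}.

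\section{Associating triples}\label{Sc:Triples}

From now on $Q$ is an automorphic loop. Its subloops and factor loops are automorphic. For $\alpha\in\aut{Q}$ we have $R_x^\alpha=R_{x\alpha}$ and $L_x^\alpha=L_{x\alpha}$. Hence \emph{the fixed points of an automorphism form a subloop, and the automorphism commutes with all translations by elements of this subloop}. We use this observation and the next proposition without further reference. Part (i) is due to Bruck and Paige \cite{BP}; for (ii) see \cite{JKNV} or \cite[\S2]{KKPV}.

\begin{proposition}
Let $x$, $y\in Q$, and let $J$ be the mapping $x\mapsto x^{-1}$.
\begin{enumerate}
\item[(i)] The subloop $\langle x\rangle$ is a group, and all left and right translations by its elements commute with each other. In particular $xy\cdot x=x\cdot yx$, so $R_{y,x}$ fixes $x$. The nuclei $\nuc{Q}$ and $\mnuc{Q}$ are normal subgroups.
\item[(ii)] $(xy)^{-1}=y^{-1}x^{-1}$, so $J$ normalizes $\mlt{Q}$. Moreover, $R_{x,y}=L_{x^{-1},y^{-1}}$.
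\end{enumerate}
\end{proposition}

Write $\A(x,y,z)$ for the statement $xy\cdot z=x\cdot yz$. The idea behind the following lemma is also from \cite{BP}.

\begin{lemma}\label{Lm:Closure}
If two arguments of $\A$ are fixed, the values of the remaining argument for which $\A$ holds form a subloop. In particular, a set on which $\A$ holds identically generates a group. Moreover, $\A(x,y,z)$ is equivalent to $\A(z,y,x)$.
\end{lemma}
\begin{proof}
Each of $xR_{y,z}=x$, $yM_{x,z}=y$ and $zL_{y,x}=z$ is equivalent to $\A(x,y,z)$, which proves the first claim. The second follows by enlarging one argument at a time. Taking inverses in $\A(x,y,z)$ gives $\A(z^{-1},y^{-1},x^{-1})$, and the first claim then gives $\A(z,y,x)$.
\end{proof}

For $x\in Q$ put
\[
 B(x)=\{b\in Q;\;R_{b,x}=1\}.
\]
Thus $b\in B(x)$ if and only if $\A(z,b,x)$ for all $z$, if and only if $\A(x,b,z)$ for all $z$. By Lemma \ref{Lm:Closure}, every $B(x)$ is a subloop, and so is $\{x;\;b\in B(x)\}$ for every $b$. In particular $B(x^{-1})=B(x)$. Also $B(x)\alpha=B(x\alpha)$ for $\alpha\in\aut{Q}$, and $\mnuc{Q}=\bigcap_xB(x)$.

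Finally, let
\[
 D_x=R_xR_{x^{-1}}=L_{x^{-1}}L_x\in\inn{Q},\qquad \delta_x(y)=(yD_x)/y.
\]
Then $W=W(Q)$ is generated by the elements $\delta_x(y)$. Automorphisms permute these elements, so $W$ is normal. By Lemma \ref{Lm:Closure},
\begin{equation}\label{Eq:Delta}
 \delta_x(y)=1\iff\A(y,x,x^{-1})\iff\A(y,x,x).
\end{equation}

We will need two results on Moufang loops, namely \cite[Theorem 1 and Corollary 2]{KKP} and \cite[Theorem VIII.10.1]{Br}.

\begin{theorem}[Kinyon, Kunen and Phillips]\label{Th:KKP}
If every two elements of an automorphic loop $L$ generate a group, then $L$ is Moufang, and $L/\nuc{L}$ is commutative of exponent dividing $3$.
\end{theorem}

\begin{theorem}[Bruck and Slaby]\label{Th:BS}
A finitely generated commutative Moufang loop is centrally nilpotent.
\end{theorem}

By \eqref{Eq:Delta}, the loop $Q/W$ satisfies $\A(y,x,x)$ identically. It therefore satisfies $\A(x,x,y)$ as well as $\A(x,y,x)$, so every two of its elements generate a group by Lemma \ref{Lm:Closure}. Hence \emph{Theorem \ref{Th:KKP} applies to $Q/W$}. What remains of Theorem \ref{Th:Main} is that $W$ is an abelian group.

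\section{Subloops with two generators}\label{Sc:TwoGenerators}

For $p$, $a$, $y\in Q$, choose $g\in\mlt{Q}$ with $ag=1$ and put
\[
 m(p,a,y)=(pg\cdot yg)g^{-1}.
\]
This is the product of $p$ and $y$ after the neutral element has been moved to $a$, as in Kikkawa's homogeneous systems \cite{Kik}. Any other choice of $g$ has the form $gh$ with $h\in\inn{Q}\le\aut{Q}$, so $m$ is well defined. It follows that $m(pk,ak,yk)=m(p,a,y)k$ for all $k\in\mlt{Q}$.

Let $\rho(a,y)$ be the permutation $p\mapsto m(p,a,y)$. Then $\rho(1,y)=R_y$ and $\rho(a,y)^k=\rho(ak,yk)$. The choices $g=R_x$ and $g=L_a^{-1}$ give, respectively,
\begin{align}
 \rho(x^{-1},y)&=R_xR_{yx}R_x^{-1}=R_xR_{y,x}^{-1}R_y,\label{Eq:RhoR}\\
 \rho(a,y)&=L_a^{-1}R_{a\backslash y}L_a.\label{Eq:RhoL}
\end{align}

For $y$, $y'\in Q$ define
\[
 E(y,y')=\{x\in Q;\;R_{y,x}=R_{y',x}\}.
\]

\begin{lemma}\label{Lm:E}
Let $x$, $y$, $y'\in Q$.
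\begin{enumerate}
\item[(i)] If $\alpha\in\aut{Q}$ fixes $x$ and commutes with $R_{y,x}$, then $x\in E(y,y\alpha)$.
\item[(ii)] $E(y,y')$ is a subloop.
\item[(iii)] If $x$, $y\in E(y,y')$, then $y'/y\in B(x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We have $R_{y,x}=R_{y,x}^\alpha=R_{y\alpha,x}$.

(ii) By \eqref{Eq:RhoL}, $m(1,a,y)=yL_a^{-1}L_{a^{-1}}L_a=a^{-1}y$. Fix $p\in Q$ and let $k=R_p^{-1}$. Then
\[
 m(p,x^{-1},y)=m(1,x^{-1}k,yk)k^{-1}=x(JkJ)R_{yk}k^{-1}.
\]
Since $J$ normalizes $\mlt{Q}$, the mapping $g_p:x\mapsto m(p,x^{-1},y)/y$ belongs to $\mlt{Q}$. So does $g_p':x\mapsto m(p,x^{-1},y')/y'$. Both send $1$ to $p$, so the set on which they agree is the fixed subloop of the inner mapping $g_p(g_p')^{-1}$ (compare \cite[Lemma 2.2]{Yi}). By \eqref{Eq:RhoR}, $xg_p=pR_xR_{y,x}^{-1}$ and $xg'_p=pR_xR_{y',x}^{-1}$. Hence $E(y,y')$ is the intersection of these subloops over all $p$.

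(iii) Put $\lambda(a,y,y')=\rho(a,y)^{-1}\rho(a,y')$. By \eqref{Eq:RhoR}, the equality $\lambda(a,y,y')=\lambda(1,y,y')$ is equivalent to $a^{-1}\in E(y,y')$, and so by (ii) to $a\in E(y,y')$. Since $xy$ and $y$ lie in $E(y,y')$, we have $\lambda(xy,y,y')=\lambda(y,y,y')$. Conjugating by $R_y^{-1}$ gives $\lambda(x,1,y'/y)=\lambda(1,1,y'/y)$. Thus $x\in E(1,y'/y)$, that is, $R_{y'/y,x}=R_{1,x}=1$.
\end{proof}

\begin{proposition}\label{Pr:Two}
For all $x$, $y\in Q$, both $\delta_x(y)$ and $(yT_x)/y$ lie in $B(x)\cap B(y)$.
\end{proposition}
\begin{proof}
Put $U_x=R_xL_{x^{-1}}\in\inn{Q}$, and let $\tau$ stand for one of the letters $D$, $U$. We claim that
\begin{equation}\label{Eq:Claim}
 \langle x,y\rangle\subseteq E(y,y\tau_x).
\end{equation}
The automorphism $R_{y,x}$ fixes $x$, so it commutes with $\tau_x$. As $\tau_x$ fixes $x$, Lemma \ref{Lm:E}(i) gives $x\in E(y,y\tau_x)$.

Now let $u=y^{-1}x$ and $h=R_{y,u}$. Then $h$ fixes $u$, and $(y^{-1}h)\cdot yu=u$. Applying $h^{-1}$ yields $y^{-1}(yh^{-1}\cdot u)=u=y^{-1}x$, so $yh^{-1}\cdot u=x$. Therefore
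\begin{align*}
 yh^{-1}D_u&=xu^{-1}=(ux^{-1})^{-1}=(y^{-1}D_x)^{-1}=yD_x,\\
 yh^{-1}U_u&=u^{-1}x=(x^{-1}u)^{-1}=(y^{-1}U_x)^{-1}=yU_x.
\end{align*}
The automorphism $h^{-1}\tau_u$ fixes $u$, commutes with $h=R_{y,u}$, and sends $y$ to $y\tau_x$. Hence $u\in E(y,y\tau_x)$. Since $\langle x,u\rangle=\langle x,y\rangle$, Lemma \ref{Lm:E}(ii) proves \eqref{Eq:Claim}.

Next, $T_x=U_{x^{-1}}^{-1}D_x$. Writing $y=y_1U_{x^{-1}}$, we get $yT_x=y_1D_x$, and by \eqref{Eq:Claim}
\[
 x,\,y\in\langle x,y_1\rangle\subseteq E(y_1,y)\cap E(y_1,yT_x)\subseteq E(y,yT_x).
\]
Both assertions now follow from Lemma \ref{Lm:E}(iii).
\end{proof}

\begin{proposition}\label{Pr:Invariance}
Let $x$, $y$, $v\in Q$ satisfy $\A(x,v,y)$. Then $R_{vD_y,x}=R_{v,x}$ and $\delta_y(v)\in B(x)$.
\end{proposition}
\begin{proof}
Let $S=\langle x,y\rangle$, and let $V$ be the set of all $w\in Q$ with $\A(s,w,s')$ for every $s$, $s'\in S$. By Lemma \ref{Lm:Closure} and the identity $\A(s,v,s)$, we have $v\in V$.

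Let $H$ be the group of those inner mappings that are words in translations by elements of $S$. It preserves $S$, and hence $V$. For $w\in V$ and $s\in S$, the automorphism $R_{w,s}$ fixes $S$ pointwise, so it centralizes $H$. By Lemma \ref{Lm:E}(i),
\begin{equation}\label{Eq:Stabilizer}
 s\in E(w,wh)\quad\text{whenever }w\in V,\ s\in S,\ h\in H,\ sh=s.
\end{equation}

Suppose that $S=\langle p,q\rangle$ and $w\in V$. Put $h=R_p\,\rho(p,pq)R_{pq}^{-1}$. By \eqref{Eq:RhoR} and \eqref{Eq:RhoL},
\[
 h=D_pR_{pq,p^{-1}}^{-1}=T_pR_qL_pR_{pq}^{-1}.
\]
The first expression shows that $h\in H$ and $ph=p$. Since $wT_p\in V$, we have $p(wT_p\cdot q)=(p\cdot wT_p)q=wp\cdot q$, so the second expression shows that $wh=wR_{p,q}$. Consequently,
\begin{equation}\label{Eq:Product}
 wD_p=wR_{p,q}R_{pq,p^{-1}}.
\end{equation}
Moreover, \eqref{Eq:Stabilizer} applied to $h$ and to $R_{p,q}$ shows that $E(w,wR_{p,q})$ contains both $p$ and $q$. By Lemma \ref{Lm:E}(ii) it contains $S$.

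Thus replacing $w\in V$ with $wR_{p,q}$ does not change $R_{w,x}$, for any generating pair $p$, $q$ of $S$. Use this for the pairs $(y,x)$ and $(yx,y^{-1})$ in turn. By \eqref{Eq:Product} we obtain $R_{vD_y,x}=R_{v,x}$, that is, $x\in E(v,vD_y)$. Also $v\in E(v,vD_y)$ by \eqref{Eq:Claim}, so $\delta_y(v)\in B(x)$ by Lemma \ref{Lm:E}(iii).
\end{proof}

\begin{corollary}\label{Cr:B}
Let $x$, $y\in Q$ and $b\in B(x)$. Then
\begin{enumerate}
\item[(i)] $\delta_y(b)\in B(x)$,
\item[(ii)] $\delta_x(b)\in\mnuc{Q}$,
\item[(iii)] $b\in B(\delta_y(x))$.
\end{enumerate}
\end{corollary}
\begin{proof}
We have $\A(x,b,y)$, and $\A(z,b,x)$ for all $z$. Proposition \ref{Pr:Invariance} gives (i) and (ii). For (iii), let $v=bD_y^{-1}$. Applying $D_y^{-1}$ to $\A(xD_y,b,y)$, which holds by Lemma \ref{Lm:Closure} because $\A(x,b,y)$ and $\A(y,b,y)$ do, we get $\A(x,v,y)$. Hence $R_{v,x}=R_{b,x}=1$. So $b\in B(x)D_y=B(xD_y)$, and together with $b\in B(x)$ this yields (iii).
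\end{proof}

\section{An exchange principle}\label{Sc:Exchange}

Call a binary relation $\sim$ on $Q$ \emph{admissible} if all sets $\{b;\;b\sim x\}$ and $\{x;\;b\sim x\}$ are subloops, and $b\sim x$ holds whenever $b\in B(x)$. Proposition \ref{Pr:Two} shows that $\delta_s(z)\sim z$ for all $s$, $z$. If we were dealing with a bilinear expression vanishing on the diagonal, we could conclude that it is skew-symmetric. Part (ii) of the next lemma is a substitute for this conclusion.

\begin{lemma}\label{Lm:Exchange}
Let $s$, $a$, $z\in Q$.
\begin{enumerate}
\item[(i)] $\delta_s(a)^{-1}\delta_s(z)\in B(a/z)$.
\item[(ii)] If $\sim$ is admissible and $\delta_s(a)\sim z$, then $\delta_s(z)\sim a$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $c=\delta_s(a)^{-1}$, $w=\delta_s(z)$ and $p=a/z$. By Proposition \ref{Pr:Two}, $c\in B(a)=B(a^{-1})$ and $w\in B(z)$.

(i) We have $a^{-1}D_s=a^{-1}c$ and $zD_s=wz$. With $u=a^{-1}z$,
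\[
 uD_s=(a^{-1}c)(wz)=a^{-1}(c\cdot wz)=a^{-1}(cw\cdot z).
\]
The inner mapping $R_zL_{a^{-1}}R_u^{-1}$ therefore sends $cw$ to $\delta_s(u)$, and it sends $p$ to $u^{-1}$. Since $\delta_s(u)\in B(u^{-1})$, we get $cw\in B(p)$.

(ii) From $c\sim z$ and $c\sim a$ we get $c\sim p$. By (i), $cw\sim p$, so $w\sim p$. Together with $w\sim z$ this gives $w\sim a$.
\end{proof}

\begin{proposition}\label{Pr:W}
Let $x$, $v\in Q$ and $t\in W$.
\begin{enumerate}
\item[(i)] If $\delta_s(v)\in B(x)$ for all $s\in Q$, then $\A(v,t,x)$.
\item[(ii)] If $b\in B(x)$, then $b$, $x$, $t$ associate in every order.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) Let $c\sim q$ mean $\A(q,c,x)$. This relation is admissible, and $\delta_s(v)\sim z$ for all $s$, $z$. By Lemma \ref{Lm:Exchange}(ii), $\A(v,\delta_s(z),x)$ for all $s$, $z$. The elements $\delta_s(z)$ generate $W$, so Lemma \ref{Lm:Closure} applies.

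(ii) It suffices to verify one order for each choice of the middle element. We have $\A(x,b,t)$ by assumption, and $\A(x,t,b)$ by (i) and Corollary \ref{Cr:B}(i). For the last case let $t'=tT_x\in W$ and $b_0=bT_x^{-1}\in B(x)$, so that $tx=xt'$ and $b_0x=xb$. Then
\[
 tx\cdot b=xt'\cdot b=x\cdot t'b=x\cdot(tb_0)T_x=tb_0\cdot x=t\cdot b_0x=t\cdot xb.\qedhere
\]
\end{proof}

\section{The subloop $W$ is an abelian group}\label{Sc:Abelian}

The two propositions of this section complete the proof of Theorem \ref{Th:Main}.

\begin{proposition}
$W$ is commutative.
\end{proposition}
\begin{proof}
Let $w=\delta_x(y)$ be a generator of $W$. Put $u=x^{-1}$, $z=yD_x$ and $h=M_{x,z}$. Since $D_x=L_uL_x$ is an automorphism fixing $x$,
\begin{equation}\label{Eq:Move}
 uh^{-1}=x\backslash\big((x\cdot uz)/z\big)=x\backslash\delta_x(z)=x\backslash(wD_x)=uw.
\end{equation}
By Proposition \ref{Pr:Two}, $zT_u=cz$ for some $c\in B(x)\cap B(z)$. Then $R_{cz}=R_cR_z$, and $h$ fixes $c$. As $T_u$ fixes $x$, we obtain
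\[
 h^{T_u}=M_{x,cz}=L_xR_cR_zL_x^{-1}R_z^{-1}R_c^{-1}=M_{x,c}\,R_chR_c^{-1}=M_{x,c}\,h.
\]
By Proposition \ref{Pr:W}(ii), $M_{x,c}$ fixes $W$ pointwise. So the restrictions of $h$ and $T_u$ to $W$ commute. By \eqref{Eq:Move}, $hT_uh^{-1}=T_{uw}$, and thus $T_u$ and $T_{uw}$ agree on $W$.

Let $t'\in W$, and write $t'=tT_u=tT_{uw}$ with $t\in W$. Since $w\in B(u)$, Proposition \ref{Pr:W}(ii) gives
\[
 u\cdot t'w=ut'\cdot w=tu\cdot w=t\cdot uw=uw\cdot t'=u\cdot wt'.
\]
Hence $t'w=wt'$. The automorphism $T_{t'}$ thus fixes every generator of $W$, and so every element of $W$.
\end{proof}

\begin{proposition}
$W$ is associative.
\end{proposition}
\begin{proof}
Write $\Ab(x,y,z)$ if the images of $x$, $y$, $z$ satisfy $\A$ in the automorphic loop $Q/\mnuc{Q}$. Lemma \ref{Lm:Closure} applies in that loop. By Corollary \ref{Cr:B}(ii) and \eqref{Eq:Delta},
\begin{equation}\label{Eq:Bar}
 \Ab(b,x,x)\quad\text{whenever }b\in B(x).
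\end{equation}

Let $z=\delta_x(y)$ be a generator of $W$. Since $z\in B(x)\cap B(y)$ and $z\in\langle x,y\rangle$, we have $z\in B(z)$. Fix $s\in Q$ and put $w=\delta_s(z)$. Then $z\in B(w)$ by Corollary \ref{Cr:B}(iii).

We claim that $\delta_a(w)\in\mnuc{Q}$ for every $a\in Q$. Let $c=\delta_s(a)^{-1}$ and $p=a/z$. Then $c\in B(a)$, and $cw\in B(p)$ by Lemma \ref{Lm:Exchange}(i). Because $z\in W$, Proposition \ref{Pr:W}(ii) and \eqref{Eq:Bar} give
\[
 \Ab(c,z,a),\quad\Ab(c,a,a),\quad\Ab(cw,p,z),\quad\Ab(cw,p,p).
\]
The first two statements imply $\Ab(c,p,a)$. The last two imply $\Ab(cw,p,a)$, since $a=pz$. Hence $\Ab(w,p,a)$. We also have $\Ab(w,z,a)$ because $z\in B(w)$. Therefore $\Ab(w,a,a)$, which is the claim, by \eqref{Eq:Delta}.

Now fix $t\in W$, and let $b\sim q$ mean $\A(b,t,q)$. This relation is admissible by Proposition \ref{Pr:W}(ii). By the claim and Proposition \ref{Pr:W}(i), $\delta_s(z)=w\sim u$ for every $u\in Q$. Lemma \ref{Lm:Exchange}(ii) turns this into $\delta_s(u)\sim z$. We have shown that
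\[
 \A(\delta_s(u),t,\delta_x(y))\quad\text{for all }s,\,u,\,x,\,y\in Q\text{ and }t\in W,
\]
and Lemma \ref{Lm:Closure} finishes the proof.
\end{proof}

\begin{remark}\normalfont
The abelian factor cannot be omitted. Let $(G,+)$ be an abelian group of odd order. The multiplication $(i,u)(j,v)=(i+j,(-1)^{ij}((-1)^ju+v))$ makes $\mathbb Z_2\times G$ into one of the dihedral automorphic loops of \cite{KKPV}. Here $\delta_{(1,0)}((0,u))=(0,-2u)$, so $W\cong G$. At the other extreme, $W=1$ in all groups and all commutative Moufang loops.
\end{remark}

\section{Simple loops and commutative loops}\label{Sc:Simple}

\begin{proof}[Proof of Theorem \ref{Th:Simple}]
Suppose that $Q$ is simple and not associative. The normal subgroups $W$ and $\nuc{Q}$ are then trivial, so $Q$ is a commutative Moufang loop by Theorem \ref{Th:KKP}. It is classical that such a loop cannot be simple and non-associative \cite[Chapter VIII]{Br}, and we recall the argument.

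Choose $x$, $y$, $z$ with $c=(xR_{y,z})/x\ne1$; then $x\ne1$. By simplicity, $x$ lies in the subloop generated by the images of $c$ under $\inn{Q}$. Only finitely many translations are needed to express this. So there is a finitely generated subloop $S$, containing $x$, $y$, $z$, in which $x$ belongs to the normal closure of $c$. By Theorem \ref{Th:BS}, there is a least $i\ge1$ such that $x$ lies in the term $Z_i(S)$ of the upper central series. Then $c\in Z_{i-1}(S)$, whence $x\in Z_{i-1}(S)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cr:Commutative}]
By Theorem \ref{Th:Main}, $W$ is an abelian group and $Q/W$ is a commutative Moufang loop. The first claim follows from Theorem \ref{Th:BS}. By Theorem \ref{Th:KKP} every cube in $Q/W$ lies in its nucleus, which gives the second claim.
\end{proof}

\section{Sylow and Hall subloops}\label{Sc:Sylow}

In this section $Q$ is finite. A characteristic subloop of a normal subloop of $Q$ is normal in $Q$, because inner mappings are automorphisms. In particular, every nontrivial solvable normal subloop contains a nontrivial abelian normal subgroup of $Q$ of prime power order: take a nontrivial Sylow subgroup of the last nontrivial term of its derived series.

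If $K$ is a normal subloop contained in $\nuc{Q}$, then for $k\in K$ we have
\[
 k\cdot xy=(x\cdot kT_x)y=x(y\cdot kT_xT_y)=xy\cdot kT_xT_y.
\]
Hence
\begin{equation}\label{Eq:Hom}
 Q\to\aut{K},\quad x\mapsto T_x|_K,\quad\text{is a homomorphism.}
\end{equation}

\begin{lemma}\label{Lm:Semisimple}
If $Q$ has no nontrivial abelian normal subgroup, then $Q$ is a group. If $|Q|$ is a prime power, then $Q$ is solvable.
\end{lemma}
\begin{proof}
In the first case $W=1$, and $K=\nuc{Q}$ has trivial center. The kernel $C$ of \eqref{Eq:Hom} meets $K$ trivially, so it embeds in the commutative Moufang loop $Q/K$. The center of $C$ is an abelian normal subgroup of $Q$, hence trivial, and $C=1$ by Theorem \ref{Th:BS}. Thus $Q$ embeds in $\aut{K}$.

In the second case $W$ is an abelian group, $\nuc{Q/W}$ is a group of prime power order, and the remaining factor is solvable by Theorems \ref{Th:KKP} and \ref{Th:BS}.
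\end{proof}

The main step is an analogue of the existence part of the Schur--Zassenhaus Theorem.

\begin{proposition}\label{Pr:Complement}
Let $Q$ be solvable, and let $N$ be an abelian normal $p$-subgroup such that $p$ does not divide $|Q/N|$. Then $Q$ has a subloop of order $|Q/N|$.
\end{proposition}
\begin{proof}
Call such a subloop $X$ a \emph{complement}. The normal subloop $X\cap N$ of $X$ has $p$-power order dividing $|X|$, so $X$ maps isomorphically onto $Q/N$. Let $Q$ be a counterexample of least order. Then $1\ne N\ne Q$.

\emph{Step 1: No proper subloop meets every coset of $N$.} Otherwise apply minimality to that subloop and its intersection with $N$.

\emph{Step 2: Every nontrivial normal subloop $S$ contains $N$, and $W\le N$.} By minimality the image of $N$ in $Q/S$ has a complement. The preimage of this complement meets every coset of $N$, so it equals $Q$, and $N\le S$. It follows that the $p'$-part of the abelian group $W$ is trivial. The image of $W$ in $Q/N$ is then a normal subloop of $p$-power order, so it is trivial.

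\emph{Step 3: The kernel $P$ of the action of $\inn{Q}$ on $Q/N$ fixes $N$ pointwise.} Let $\alpha\in P$ have order prime to $p$, and let $x\in Q$. Then $L_x\alpha L_x^{-1}$ preserves $N$, so it equals $hR_n$ for some $h\in\inn{Q}$ and $n\in N$. It thus acts on the abelian $p$-group $N$ as an affine permutation of order prime to $p$, and it fixes the average of an orbit. Hence $\alpha$ has a fixed point in every coset $xN$, and $\alpha=1$ by Step 1. So $P$ is a normal $p$-subgroup of $\inn{Q}$. Its fixed points in $N$ form a nontrivial normal subloop of $Q$, which equals $N$ by Step 2.

\emph{Step 4: Construction of a normal subgroup $K$.} Since $W\le N$, Theorem \ref{Th:KKP} applies to $Q/N$. The nucleus of $Q/N$ is nontrivial, for otherwise $Q/N$ would be a commutative Moufang loop with trivial center, contrary to Theorem \ref{Th:BS}. Let $K/N$ be a minimal normal subloop of $Q/N$ inside this nucleus. It is an abelian $q$-group for a prime $q\ne p$. If $K=Q$, then $Q/N$ is cyclic, so $Q$ is a cyclic group by Step 1 and is not a counterexample. Thus $K\ne Q$, and $N$ has a complement $K_0\cong K/N$ in $K$.

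For $z\in K$ and $x\in Q$, the three mappings
\begin{equation}\label{Eq:Three}
 R_{z,x},\quad R_{x,z},\quad M_{z,x}
\end{equation}
belong to $P$. They all fix $y$ if and only if $x$, $y$, $z$ associate in every order, and by Step 3 this is the case for $y\in N$. So $\A$ holds on $K_0\cup N$, and $K$ is a group by Lemma \ref{Lm:Closure}. Its Sylow $q$-subgroup $K_0$ is not normal in $K$, since otherwise it would be normal in $Q$, contrary to Step 2. Thus $N\not\le Z(K)$, and $Z(K)=1$ by Step 2.

\emph{Step 5: $K\le\nuc{Q}$.} We first show that if $\alpha\in P$ fixes $K$ pointwise, then $\alpha=1$. Let $x\in Q$ and $x\alpha=nx$ with $n\in N$. For $z\in K$ write $zx=xz'$ with $z'\in K$. Applying $\alpha$ gives $z\cdot nx=nx\cdot z'$, so by Step 4
\[
 zn\cdot x=z\cdot nx=nx\cdot z'=n\cdot xz'=n\cdot zx=nz\cdot x.
\]
Hence $n\in Z(K)=1$, as required.

If $x$, $z\in K$, the mappings \eqref{Eq:Three} fix the group $K$ pointwise, so they are trivial. Therefore every triple with two entries in $K$ associates. This says that the mappings \eqref{Eq:Three} fix $K$ pointwise for all $z\in K$ and $x\in Q$. They too are trivial, and $K\le\nuc{Q}$.

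\emph{Step 6: The Frattini argument.} By \eqref{Eq:Hom}, $X=\{x\in Q;\;K_0T_x=K_0\}$ is a subloop. It is proper because $K_0$ is not normal in $K$. For $x\in Q$, Sylow's Theorem in $K=K_0N$ gives $n\in N$ with $K_0T_x=K_0T_n$, and then $xn^{-1}\in X$. So $X$ meets every coset of $N$, contradicting Step 1.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:Sylow}]
Assume that $Q$ is solvable or that $\pi$ consists of one prime. We find a Hall $\pi$-subloop by induction on $|Q|$. If $Q$ has no nontrivial abelian normal subgroup, it is a group by Lemma \ref{Lm:Semisimple}, and the classical theorems apply. Otherwise $Q$ has a nontrivial abelian normal $r$-subgroup $N$ for some prime $r$. Let $X/N$ be a Hall $\pi$-subloop of $Q/N$. If $r\in\pi$, then $X$ is a Hall $\pi$-subloop of $Q$. If $r\notin\pi$, note that $X$ is solvable, either because $Q$ is, or by Lemma \ref{Lm:Semisimple} applied to $X/N$. Proposition \ref{Pr:Complement} then gives a subloop of order $|X/N|$, which is the $\pi$-part of $|Q|$.
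\end{proof}

\end{document}
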